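\documentclass[12pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin = 1 in]{geometry}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Thintro}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sI}{\mathsf{I}}

\title{Limit laws for random walks on Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fluctuations of the word length, in the standard generators, of every finitely supported admissible random walk on Thompson's group $F$. They have order $\sqrt n$, and the rescaled length converges to a Brownian motion plus positive multiples of zero, one or two Bessel processes of dimension three. The Central Limit Theorem holds if and only if the walk has a non-zero drift at both ends of the line. In particular, it fails for every symmetric walk.

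The main step is an estimate of the length that is lost when two independent walks are multiplied. This loss can be as large as the fluctuations themselves. We show that, up to a polynomially smaller error, it only depends on the images of the two paths in the abelianization of $F$. After subtraction of the corresponding term, the word length becomes an almost additive process.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notations and main results}

Let $\DD=\ZZ[1/2]$. We view Thompson's group $F$ as the group of increasing piecewise affine homeomorphisms of $\RR$ that have finitely many breakpoints, all in $\DD$, whose slopes are powers of $2$, and that are integer translations near $-\infty$ and near $+\infty$; see \cite{CFP,BB}. Its standard generators are
\[
x_0(t)=t-1,\qquad x_1(t)=\begin{cases} t & \text{if } t\le 0,\\ t/2 & \text{if } 0\le t\le 2,\\ t-1 & \text{if } t\ge 2.\end{cases}
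\]
We write $|f|$ for the word length with respect to $\{x_0^{\pm1},x_1^{\pm1}\}$ and $e$ for the identity. We define two homomorphisms $a^-,a^+:F\to\ZZ$ by
\[
f(t)=t+a^-(f)\ \text{ near }-\infty,\qquad f(t)=t-a^+(f)\ \text{ near }+\infty .
\]
The pair $(a^-,a^+)$ is the abelianization map $F\to\ZZ^2$.

Let $\mu$ be a finitely supported probability measure on $F$. It is \textbf{admissible} if its support generates $F$ as a semi-group. Let $(s_n)_{n\ge1}$ be independent with law $\mu$ and let $w_n=s_n\cdots s_1$. The \textbf{drifts} of $\mu$ are the two numbers $\bar a^\pm=\EE\, a^\pm(s_1)$. We write $\sigma^\pm$ for the standard deviation of $a^\pm(s_1)$ and $\ell=\lim_n\EE|w_n|/n$ for the rate of escape.

\begin{Thintro}[Scaling limit of the word length]\label{th:main}
Let $\mu$ be a finitely supported admissible probability measure on $F$. There are constants $\kappa^-,\kappa^+$ and a centred Brownian motion $(G,B^-,B^+)$ in $\RR^3$ such that the processes
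\[
\left(\frac{|w_{\lfloor nt\rfloor}|-\ell nt}{\sqrt n}\right)_{0\le t\le1}
\]
converge in law, for the uniform topology, to
\begin{equation}\label{limit}
Z_t=G_t+\kappa^-\Big(2\max_{s\le t}B^-_s-B^-_t\Big)+\kappa^+\Big(2\max_{s\le t}B^+_s-B^+_t\Big).
\end{equation}
At $t=1$, all moments converge. The vector $(B_1^-,B_1^+)$ has the same covariance as $(a^-(s_1),a^+(s_1))$. For each sign, $\kappa^\pm>0$ if $\bar a^\pm=0$, and $\kappa^\pm=0$ otherwise.
\end{Thintro}

By Pitman's theorem \cite{Pitman}, each bracket in \eqref{limit} is $\sigma^\pm$ times a Bessel process of dimension three. Theorem \ref{th:main} decides which of these walks satisfy the Central Limit Theorem.

\begin{Thintro}[Criterion for the Central Limit Theorem]\label{th:clt}
Under the same assumptions, $\mathrm{Var}(|w_n|)/n$ has a finite positive limit and
\begin{equation}\label{mean}
\EE|w_n|=\ell n+(\kappa^-\sigma^-+\kappa^+\sigma^+)\sqrt{8n/\pi}+o(\sqrt n).
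\end{equation}
The limit law of $(|w_n|-\ell n)/\sqrt n$ is Gaussian if and only if $\bar a^-\neq0$ and $\bar a^+\ne0$. In particular, it is not Gaussian for the simple random walk.
\end{Thintro}

The Central Limit Theorem for the word length is well understood in negative curvature. Benoist and Quint \cite{BQ} proved it for hyperbolic groups, after work of Bj\"orklund \cite{Bj} on the Green metric. Mathieu and Sisto \cite{MS} proved it for acylindrically hyperbolic groups. These results do not cover $F$, which has no non-abelian free subgroup.

On $F$, the known results concern the first order. Kaimanovich \cite{Ka} proved that the walks considered here have a non-trivial Poisson boundary, which implies $\ell>0$. The walk induced on the dyadic numbers was studied in \cite{Mi,Ka,Mo}, and the word length was explored numerically in \cite{BCW}. The non-amenability of $F$ was announced in \cite{OAI}; we do not use it. To our knowledge, neither the limit law nor the order of magnitude of the fluctuations was known, even for the simple random walk.

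\subsection{Asymptotics of the length-cancellation}

For $l\le n$, let $w_{l,n}=s_n\cdots s_{l+1}$ and $a_n^\pm=a^\pm(w_n)$. For $l\le m\le n$, the \textbf{cancellation} and the \textbf{overlaps} are
\begin{align*}
\Gamma(l,m,n)&=|w_{l,m}|+|w_{m,n}|-|w_{l,n}|,\\
N^\pm(l,m,n)&=\min\Big\{\max_{l\le i\le m}a_i^\pm,\ \max_{m\le i\le n}a_i^\pm\Big\}-a_m^\pm .
\end{align*}
The criterion of Mathieu and Sisto \cite{MS} gives a Gaussian limit when $\Gamma$ is bounded in $\mathrm L^2$. The next result, from which the two theorems follow, shows that $\EE\,\Gamma(0,n,2n)$ has order $\sqrt n$ as soon as one drift vanishes. We write $\|\cdot\|_r$ for the $\mathrm L^r$ norm of a random variable.

\begin{Th}[Asymptotics of the cancellation]\label{th:cancel}
Let $\mu$ be finitely supported and admissible. There are constants $\kappa^\pm$, positive if $\bar a^\pm=0$ and zero otherwise, with the following property. For all $r\ge1$ and $\varepsilon>0$ there are $C,\eta>0$ such that, for all $l<m<n$, with $p=m-l$ and $q=n-m$,
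\begin{equation}\label{cancel}
\big\|(\Gamma-2\kappa^-N^--2\kappa^+N^+)(l,m,n)\big\|_r\le C\min\big\{(p+q)^{1/2-\eta},\ (pq)^{1/4}(p+q)^{\varepsilon}\big\}.
\end{equation}
\end{Th}

Here is the mechanism. By a formula of Belk and Brown, $|w_n|$ is a sum of contributions of the points $x\in\DD$. Up to boundary terms, the contribution of $x$ only changes when its trajectory $w_n(x)$ visits a fixed finite set $K$. A point can therefore contribute to the cancellation only if it visits $K$ both before and after time $m$.

On a unit interval, the probability of visiting $K$ need not be summable in $x$, but it is square summable. Since two independent visits are required, each unit interval contributes a bounded amount on average. The number of unit intervals that both halves of the walk bring near the origin is $N^-+N^+$, up to a constant. We obtain \eqref{cancel} from a law of large numbers along these intervals.

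\section{Word length and locality}\label{sec:length}

This section is deterministic.

\subsection{The formula of Belk and Brown}

A \emph{standard interval} is an interval $[k2^{-j},(k+1)2^{-j}]$ with $k\in\ZZ$ and $j\ge0$. It is a \emph{cell} if $j=0$. A standard interval is \emph{rigid} for $f\in F$ if $f$ maps it affinely onto a standard interval. Standard subintervals of rigid intervals are rigid, and only finitely many standard intervals are not rigid. The maximal rigid intervals are the \emph{leaves} of $f$. They tile $\RR$, and their images are the leaves of $f^{-1}$.

A standard interval $I$ with left endpoint $x$ receives the first label $\lab(I)$ that applies in the following list:
\begin{itemize}
\item $\sL$, if $x$ is an integer and $x\le0$;
\item $\sN$, if $I$ is the left half of a standard interval;
\item $\sR$, if $x$ is an integer;
\item $\sI$, in all other cases.
\end{itemize}
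Pairs of labels have the following symmetric weights:
\[
\begin{array}{c|cccc}
W&\sL&\sN&\sR&\sI\\\hline
\sL&2&1&1&1\\
\sN&1&2&2&2\\
\sR&1&2&2&0\\
\sI&1&2&0&0
\end{array}
\]

\begin{Def}
Let $f\in F$ and $x\in\DD$. If $x$ is interior to a leaf of $f$, set $\varphi(f,x)=0$. Otherwise, let $I$ be the leaf with left endpoint $x$ and set
\[
\varphi(f,x)=\one_{x\notin\ZZ}+\one_{f(x)\notin\ZZ}+W\big(\lab(I),\lab(f(I))\big).
\]
Let $\alpha^-(f)$ be the least integer $\alpha\ge0$ such that $f(-\alpha)\le0$ and $f$ is a translation on $(-\infty,-\alpha]$. Let $\alpha^+(f)$ be the least integer $\alpha\ge1$ such that $f(\alpha)\ge1$ and $f$ is a translation on $[\alpha,+\infty)$.
\end{Def}

\begin{Th}[{Belk and Brown \cite[Section 4]{BB}}]\label{th:BB}
For all $f\in F$,
\[
|f|=\sum_{-\alpha^-(f)<x<\alpha^+(f)}\varphi(f,x).
\]
\end{Th}

This is their simplification of Fordham's formula \cite{Fo}, written in coordinates. The leaves of $f$ and their images are the leaves of the two forests of the reduced forest diagram, with both pointers at $[0,1]$. Their endpoints are the spaces of the diagram, and $[-\alpha^-(f),\alpha^+(f)]$ is its support. The two indicators count the carets.

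We have $0\le\varphi\le4$, $\varphi(e,\cdot)=2\cdot\one_\ZZ$, and
\begin{equation}\label{sym}
\varphi(f^{-1},f(x))=\varphi(f,x).
\end{equation}
Outside the range of the sum in Theorem \ref{th:BB}, $\varphi(f,x)=\varphi(e,x)$. Hence
\begin{equation}\label{Lambda}
|f|=\Lambda(f)+2\big(\alpha^-(f)+\alpha^+(f)-1\big),\qquad \Lambda(f):=\sum_{x\in\DD}\big(\varphi(f,x)-\varphi(e,x)\big).
\end{equation}

\subsection{Locality}

We write $\tau_j$ for the translation by $j\in\ZZ$.

\begin{Lem}\label{lem:local}
Let $f\in F$ and $x\in\DD$.
\begin{enumerate}
\item Let $s\in F$ and let $R$ be an integer such that $|a^\pm(s)|<R$ and $s$ is a translation on $(-\infty,-R]$ and on $[R,+\infty)$. There is a finite set $K\subset\DD\cap[-R,R]$, depending only on $s$ and $R$, such that $\varphi(sf,x)=\varphi(f,x)$ whenever $f(x)\notin K$.
\item Let $f'\in F$ agree with $f$ on a closed half-line $H$ containing $x$. If $f$ has a breakpoint strictly between $x$ and the endpoint of $H$, then $\varphi(f',x)=\varphi(f,x)$.
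\item If $x$ and $x-j$ are both negative, or both at least $1$, then $\varphi(f\tau_j,x-j)=\varphi(f,x)$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $y\in\DD\setminus\ZZ$, let $I_y$ be the standard interval with midpoint $y$. Let $K$ consist of the integers of $[-R,R]$ and of the points $y$ such that $I_y$ is not rigid for $s$. Put $g=f^{-1}$ and $y=f(x)\notin K$. By \eqref{sym}, we must show that $\varphi(gs^{-1},s(y))=\varphi(g,y)$.

Suppose that $y\notin\ZZ$. Then $y$ is interior to a leaf of $g$ exactly when $I_y$ is rigid for $g$, and every standard interval with left endpoint $y$ lies in $I_y$. The map $s$ sends $I_y$ affinely onto $I_{s(y)}$. It thus sends the standard intervals that start at $y$ to those that start at $s(y)$, with the same labels. This gives the equality. If $y\in\ZZ$, then $|y|>R$, the map $s$ is an integer translation on $[y,y+1]$, and $s(y)$ has the sign of $y$. The same argument applies.

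In (2), the breakpoint is common to $f$ and $f'$. An interval that contains $x$ and is rigid for one of the two maps therefore lies in $H$, and is rigid for both. Point (3) is immediate from the definition of the labels.
\end{proof}

For $u,h\in F$, we define the local defect
\[
\delta(u,h;x)=\varphi(hu^{-1},u(x))-\varphi(u,x)-\varphi(h,x)+\varphi(e,x).
\]
By \eqref{sym}, it is symmetric in $(u,h)$ and vanishes if $u=e$ or $h=e$. Also $|\delta|\le8$. Writing $\varphi(u,x)=\varphi(u^{-1},u(x))$, and summing the first two and the last two terms separately, we get
\begin{equation}\label{sumdelta}
\sum_{x\in\DD}\delta(u,h;x)=\Lambda(hu^{-1})-\Lambda(u^{-1})-\Lambda(h).
\end{equation}

\subsection{Removing carets}

The next lemma will give the positivity of $\kappa^\pm$.

\begin{Lem}\label{lem:short}
Let $\mathcal C$ be a finite set of cells, all in $(-\infty,0]$ or all in $[1,+\infty)$. Let $y\in F$ fix $[0,1]$ and have slope $2$ on the cells of $\mathcal C$ and slope $1$ elsewhere. Suppose that $f\in F$ fails to be affine on the right half of each cell of $\mathcal C$. Then
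\[
|fy^{-1}|\le|f|-\#\mathcal C' .
\]
Here $\mathcal C'=\mathcal C$ in the second case. In the first case, $\mathcal C'$ consists of the cells of $\mathcal C$ whose midpoint is not mapped by $f$ to a non-positive integer.
\end{Lem}

\begin{proof}
The leaves of $fy^{-1}$ are the images under $y$ of the leaves of $f$. The cells of $\mathcal C$ lie in $[-\alpha^-(f),\alpha^+(f)]$, so the image of this interval under $y$ contains $[-\alpha^-(fy^{-1}),\alpha^+(fy^{-1})]$. Since $\varphi\ge0$, it suffices to compare $\varphi(fy^{-1},y(x))$ with $\varphi(f,x)$. They can differ only if $x$ is the left endpoint or the midpoint of a cell of $\mathcal C$. At a midpoint, the term $\one_{x\notin\ZZ}$ drops by one, and the leaf of $f$ starting there has label $\sN$.

In the first case, the label at the left endpoint stays $\sL$ and the label at the midpoint becomes $\sL$. The change at the midpoint is $0$ if the image leaf has label $\sL$, and $-2$ otherwise.

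In the second case, the label at the midpoint stays $\sN$, so the change there is $-1$. The label at the left endpoint stays $\sN$ or becomes $\sR$, and $W(\sR,\cdot)\le W(\sN,\cdot)$.
\end{proof}

\section{Pivotal levels and gain of summability}\label{sec:proba}

In this section we prove Theorem \ref{th:cancel}. Constants $C,c>0$ may change from line to line. They depend on $\mu$, and on $r$ and $\varepsilon$ when these appear.

\subsection{Setting}

Rounding $l,m,n$ to multiples of a fixed integer changes $\Gamma$ and $N^\pm$ by bounded amounts. We may thus replace $\mu$ by a convolution power, and assume the following in place of admissibility.
\begin{enumerate}
\item[(H1)] Each element of $F$ has a positive power in the semi-group generated by $\supp\mu$.
\item[(H2)] The support of $\mu$ contains $e$, two translations $\tau_{\pm j_0}$ with $j_0\ge1$, and an element $z\ne e$ that is the identity outside $[1/2,1]$.
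\end{enumerate}
Indeed, (H1) holds for all convolution powers. For (H2), write $e$ as a word of length $j_0\ge1$ in $\supp\mu$. Every $j_0$-th power in $F$ is a word whose length is a multiple of $j_0$, and finitely many such words can be padded to a common length.

Both properties also hold for the law $\check\mu$ of $s_1^{-1}$. They imply that $(a^-(s_1),a^+(s_1))$ has a non-degenerate covariance matrix.

Fix $R$ and $K$ that satisfy Lemma \ref{lem:local}(1) for all $s\in\supp\mu\cup\supp\check\mu$, with $K$ containing the integers of $[-R,R]$. We partition $\DD$ into the sets
\[
U=\DD\cap[-R,R],\qquad C_k^-=\DD\cap[-R-k,-R-k+1),\qquad C_k^+=-C_k^-\qquad(k\ge1).
\]
The two ends of the line are treated in the same way, except in the use of Lemma \ref{lem:short}. We write the arguments for the left end and drop the sign from the notation.

For $k\ge0$, let $T_k=\inf\{n: a_n\ge k\}$. For $k\ge1$, let $H_k=(-\infty,-R-k+1]$. By induction on $n$,
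\begin{equation}\label{untouched}
w_n=\tau_{a_n}\quad\text{on }H_k,\quad\text{for all }n\le T_k .
\end{equation}
Thus no point of $C_k$ visits $K$ before time $T_k$, and $w_{T_k}(C_k)\subset U$ when $T_k<\infty$.

\subsection{Square summability}

The transience of the trajectories $(w_n(x))_n$ is known \cite{Mi,Ka}. We need a quantitative version in $\ell^2$.

\begin{Lem}\label{lem:l2}
For all $t\ge0$,
\[
\Big(\sum_{x\in U}\PP\big(\exists n\ge t:\ w_n(x)\in K\big)^2\Big)^{1/2}\le C(1+t)^{-1/13}.
\]
\end{Lem}

\begin{proof}
For $x,y\in U$, let $Q(x,y)$ be the probability that the trajectory of $x$ returns to $U$ and that its first return is at $y$. The row sums of $Q$ are at most $1$. By reversal of paths, the transpose of $Q$ is the corresponding kernel for $\check\mu$, so the column sums are at most $1$ too. We use Schur's test: a non-negative kernel with row sums at most $\rho_1$ and column sums at most $\rho_2$ has norm at most $\sqrt{\rho_1\rho_2}$ on $\ell^2(U)$.

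Choose $g_1,\dots,g_5\in F$ that map $[-R,R]$ into five disjoint subintervals of $[-R,R]$. Their positive powers do the same. By (H1), we may assume that each $g_i$ is a product of at most $M$ elements of $\supp\mu$. Put
\[
\overline Q=\frac1M\sum_{i=1}^MQ^i,\qquad V(x,y)=\one_{y\in\{g_1(x),\dots,g_5(x)\}} .
\]
Then $\overline Q\ge\theta V$ for some $\theta>0$. The kernel $V$ has row sums $5$ and column sums at most $1$. Therefore
\[
\|\overline Q\|\le\theta\|V\|+\|\overline Q-\theta V\|\le\theta\sqrt5+\sqrt{1-5\theta}<1 .
\]

The coefficient of $Q^i$ in $\sum_{j\ge0}\overline Q^{\,j}$ is the probability that a walk with steps uniform in $\{1,\dots,M\}$ visits $i$. This is at least $1/M$. So $\sum_{i\ge0}Q^i$ is a bounded operator, which proves the lemma for $t\le1$. Its square $\sum_i(i+1)Q^i$ is bounded as well. By positivity, $\|\sum_{i\ge j}Q^i\|\le C/j$ for $j\ge1$.

Let $Q'$ be the part of $Q$ that comes from returns taking a time at least $t/j$. A trajectory that leaves $U$ lands within distance $R$ of it. It then moves by the increments of $a^-$ or of $-a^+$ until it comes back, and it cannot jump over $U$. For a non-constant walk on $\ZZ$ with bounded steps, the first passage time $T$ above a fixed level satisfies $\PP(v\le T<\infty)\le Cv^{-1/2}$. This is classical for centred walks \cite[Chapter XII]{Feller}, and the decay is exponential otherwise. Schur's test gives $\|Q'\|\le C(j/t)^{1/4}$.

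A visit to $K$ at a time at least $t$ either comes at the $j$-th return or later, or follows an excursion of length at least $t/j$ among the first $j$. Its probability is thus at most
\[
\Big(\sum_{i\ge j}Q^i+\sum_{i+i'<j}Q^iQ'Q^{i'}\Big)\one_K(x).
\]
This function has $\ell^2$ norm at most $C(j^{-1}+j^{9/4}t^{-1/4})$. Take $j=\lceil t^{1/13}\rceil$.
\end{proof}

\subsection{Pivotal levels}

We now isolate steps that can be resampled without affecting the rest of the construction, in the manner of Gou\"ezel's pivotal times \cite{Go}. Let $J=(R+1)j_0$. Fix an integer $L>(R+3)R$ that belongs to the subgroups of $\ZZ$ generated by $a^-(\supp\mu)$ and by $a^+(\supp\mu)$. Note that $R<J<L$.

\begin{Def}
A level $k\in\{L,2L,\dots\}$ is \emph{pivotal} if $T_k<\infty$, $a_{T_k}=k$, the $R+1$ steps after time $T_k$ equal $\tau_{j_0}$, and the next step is $z^{\xi_k}$ with $\xi_k\in\{0,1\}$. We set $c_k=[-k-J,1-k-J]$ and $z_k=\tau_{-k-J}\,z\,\tau_{k+J}$.
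\end{Def}

The map $z_k$ is the identity outside the right half of $c_k$. At the right end of the line, one uses $\tau_{-j_0}$, the cell $[k+J,k+J+1]$, and the translate of $z$ to this cell. Let $\mathcal S$ be the $\sigma$-algebra generated by the sequence of steps in which the values $\xi_k$ are erased.

\begin{Lem}\label{lem:pivot}
\begin{enumerate}
\item On $\{T_{k-L}<\infty\}$, the steps up to time $T_{k-L}+R+2$ determine which levels below $k$ are pivotal. Given these steps, $k$ is pivotal with probability at least $c$.
\item The sequence $(a_n)$ and the set of pivotal levels are $\mathcal S$-measurable. Given $\mathcal S$, the $\xi_k$ are independent Bernoulli variables of parameter $\mu(z)/(\mu(e)+\mu(z))$.
\item There are $\mathcal S$-measurable elements $w_n^0$ such that $w_n=w_n^0z_k^{\xi_k}$ on $c_k$, whenever $k$ is pivotal and $n\ge T_{k+L}$.
\end{enumerate}
\end{Lem}

\begin{proof}
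By the choice of $L$, we have $T_{k-L}+R+2<T_k$. At time $T_{k-L}+R+2$, the difference $k-a_n$ is positive and bounded. It lies in the group generated by $a(\supp\mu)$, which is also the semi-group generated by this set, since the set has elements of both signs. So there is a word of bounded length that leads exactly to level $k$. If we omit its zero steps and put its negative steps first, it stays below $k$ until its end. This proves (1).

Since $a(e)=a(z)=0$, changing some $\xi_k$ changes neither $(a_n)$ nor the set of pivotal levels. This gives (2).

Let $k$ be pivotal and $n=T_k+R+1$. By \eqref{untouched}, $w_n=\tau_{k+J}$ on $H_k$, which contains $c_k$. Hence $zw_n=w_nz_k$. Let $w^0$ be the walk obtained by setting all $\xi_k$ to $0$. By induction, $w_n=w_n^0\prod_kz_k^{\xi_k}$ for all $n$, the product being over the pivotal steps made by time $n$. The cells $c_k$ are disjoint, and (3) follows.
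\end{proof}

\begin{Lem}\label{lem:break}
Let $g\in F$, let $k,t\ge1$ be integers, and let $\theta$ be a finite time that is a function of $(a_n)$. Then
\[
\PP\big(\theta\ge T_{k+t}\text{ and }w_\theta g^{-1}\text{ is affine on }g([-R-k-t,-R-k])\big)\le Ce^{-ct}.
\]
Consequently, $\big\|\alpha^-(w_n)-\max_{i\le n}a_i\big\|_r\le C\log(n+2)$.
\end{Lem}

\begin{proof}
If $k'\in[k,k+t-L]$ is a multiple of $L$, then $c_{k'}\subset[-R-k-t,-R-k]$. By Lemma \ref{lem:pivot}(1), the event that $T_{k+t}<\infty$ and fewer than $ct$ of these levels are pivotal has probability at most $Ce^{-ct}$. The maps $w_\theta^0g^{-1}$ and $w_\theta^0z_{k'}g^{-1}$ differ on $g(c_{k'})$ and agree at its endpoints, so at most one of them is affine there. The first claim follows from Lemma \ref{lem:pivot}(2) and (3).

Let $A=\max_{i\le n}a_i$. By \eqref{untouched}, $\alpha^-(w_n)\le R+A$. If $\alpha^-(w_n)<A-t$, the event above occurs with $g=e$, $\theta=n$ and $k=A-t$. A union bound over $k\le Rn$ shows that this has probability at most $Cne^{-ct}$.
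\end{proof}

\subsection{Moments of the defect}

Seen from time $m$, the future and the past are two independent walks. Let $(h_i)$ be a left random walk with step law $\mu$, and let $(u_i)$ be an independent one with step law $\check\mu$. We identify $w_{m,n}$ with $h_q$ and $w_{l,m}$ with $u_p^{-1}$, and from now on $n=p+q$. Objects attached to $(u_i)$ carry a check. The overlaps become
\[
N^\pm=\min\Big\{\max_{i\le p}a^\pm(u_i),\ \max_{i\le q}a^\pm(h_i)\Big\}.
\]
If $\bar a^\pm=0$, the maximal Hoeffding inequality gives $\PP(N^\pm>v)\le e^{-cv^2/\min(p,q)}$. Otherwise one of the two walks has a negative drift, and $\PP(N^\pm>v)\le e^{-cv}$.

Let $V_q=\{x:\exists i<q,\ h_i(x)\in K\}$. By Lemma \ref{lem:local}(1),
\begin{equation}\label{frozen}
\delta(u,h_{i+1};x)=\delta(u,h_i;x)\quad\text{if }h_i(x)\notin K,
\end{equation}
and likewise in the first variable. So $\delta(u_p,h_q;x)=0$ unless $x\in V_q\cap\check V_p$. We bound this intersection by adapting the moment argument of Le Gall and Rosen \cite{LR} for ranges of random walks.

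\begin{Lem}\label{lem:moments}
For all integers $r\ge1$ and all $\varepsilon>0$, we have $\|\#(V_q\cap\check V_p)\|_r\le C(pq)^{1/4}n^\varepsilon$.
\end{Lem}

\begin{proof}
Since $\#V_q\le n\,\#K$, we may discard events whose probability decays faster than any power of $n$. Let $\rho=\min(p,q)^{1/2}n^\varepsilon$ and $\Omega=\DD\cap[-R-\rho,R+\rho]$. The intersection lies in $\Omega$ unless $\max(N^-,N^+)>\rho$, which is such an event.

Let $\mathcal G_i$ be the event that, for each sign with $\bar a^\pm>0$, we have $a^\pm(h_{j'})-a^\pm(h_j)\ge-n^\varepsilon$ for all $j\le j'\le i$. The complement of $\mathcal G_q$ may be discarded too.

Let $v(x)=\PP(x\in V_q)$. We claim that
\begin{equation}\label{Mq}
\sum_{x\in\Omega}v(h_i(x))^2\le M_q:=Cq^{1/2}n^\varepsilon\quad\text{on }\mathcal G_i .
\end{equation}
Lemma \ref{lem:l2} gives $\sum_Uv^2\le C$. With the Markov property at $T_k$, it also gives $\sum_{C_k}v^2\le C\,\PP(T_k<q)$. If $\bar a^-\le0$, the sum of the latter bounds over $k$ is at most $C\sqrt q$. Suppose that $\bar a^->0$. A point to the left of $-R$ moves by the increments of $a^-$, and any other point stays to the right of $-2R$ after one step. Hence $h_i(\Omega)\subset[-2R-\rho-n^\varepsilon,+\infty)$ on $\mathcal G_i$, and this half-line meets at most $C\rho$ of the sets $C_k$. The right end is similar, and \eqref{Mq} follows.

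Let $\theta(x)$ be the first time at which $h_i(x)\in K$, and let
\[
A_r(x_1,\dots,x_r)=\PP\big(\theta(x_1)\le\dots\le\theta(x_r)<q,\ \mathcal G_{\theta(x_r)}\big).
\]
The Markov property at $\theta(x_{r-1})$, Minkowski's inequality and \eqref{Mq} give
\[
\|A_r(x_1,\dots,x_{r-1},\cdot)\|_{\ell^2(\Omega)}\le M_q^{1/2}A_{r-1}(x_1,\dots,x_{r-1}),
\]
with $A_0=1$. So $\|A_r\|_{\ell^2(\Omega^r)}\le M_q^{r/2}$. Summing over the orders of the visits, the function $\PP(x_1,\dots,x_r\in V_q,\ \mathcal G_q)$ has norm at most $r!\,M_q^{r/2}$ in $\ell^2(\Omega^r)$. The same holds for the past. By independence and the Cauchy--Schwarz inequality,
\[
\EE\big(\#(\Omega\cap V_q\cap\check V_p)^r\,\one_{\mathcal G_q\cap\check{\mathcal G}_p}\big)\le(r!)^2(M_pM_q)^{r/2}.\qedhere
\]
\end{proof}

\subsection{A law of large numbers along the overlap}

Let $\delta_k(u,h)=\sum_{x\in C_k}\delta(u,h;x)$. Let $\mathcal F_k$ be generated by the two walks up to the times $T_k$ and $\check T_k$. For $t\ge0$, let $E_k^t$ be the number of $x\in C_k$ with the following two properties:
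\begin{itemize}
\item both trajectories $(h_i(x))_{i\ge0}$ and $(u_i(x))_{i\ge0}$ visit $K$;
\item the first does so at a time $i\ge T_k+t$, or the second does so at a time $i\ge\check T_k+t$.
\end{itemize}
Lemma \ref{lem:l2}, independence and the Cauchy--Schwarz inequality give
\begin{equation}\label{Ekt}
\EE(E_k^t\mid\mathcal F_k)\le C(1+t)^{-1/13}\quad\text{on }\{T_k,\check T_k<\infty\}.
\end{equation}
Note that $\{k\le N\}\in\mathcal F_k$, and that $\delta_k(u_p,h_q)=0$ for $k>N$.

\begin{Prop}\label{prop:lln}
Suppose that $\bar a^-=0$. There is a constant $\gamma^-\in\RR$ such that, for all $p,q\ge1$,
\[
\EE\Big|\sum_{k\ge1}\delta_k(u_p,h_q)-\gamma^-N^-\Big|\le Cn^{1/2-1/260}.
\]
\end{Prop}

\begin{proof}
Here all $T_k$ and $\check T_k$ are finite. Fix an integer $t\ge1$.

\emph{Step 1: we forget the late steps.} Let $\delta_k^t=\delta_k(u_{\check T_k+t},h_{T_k+t})$. At most $t\,\#K$ points of $C_k$ visit $K$ before time $T_k+t$, so $|\delta_k^t|\le8t\,\#K$. By \eqref{frozen},
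\[
|\delta_k(u_p,h_q)-\delta_k^t|\le16E_k^t\quad\text{if }T_k+t\le q\text{ and }\check T_k+t\le p .
\]
This condition is $\mathcal F_k$-measurable and fails for at most $2Rt$ levels $k\le N$. For these levels we use the bound $16E_k^0$. Since $\EE N\le C\sqrt n$, \eqref{Ekt} gives
\begin{equation}\label{step1}
\EE\Big|\sum_{k\ge1}\delta_k(u_p,h_q)-\sum_{k=1}^N\delta_k^t\Big|\le C(\sqrt n\,t^{-1/13}+t).
\end{equation}
For the same reason, $\EE|\delta_k^t-\delta_k^{t'}|\le Ct^{-1/13}$ for all $t'\ge t$.

\emph{Step 2: we forget the early steps.} For $k>t+1$, let $k_0=k-t-1$. Define
\[
h^\sharp=h_{T_k+t}\,h_{T_{k_0}}^{-1}\,\tau_{a(h_{T_{k_0}})},
\]
and define $u^\sharp$ in the same way. By \eqref{untouched}, these maps agree on $H_{k_0}$ with $h:=h_{T_k+t}$ and $u:=u_{\check T_k+t}$. The interval $I=[-R-k_0-t,-R-k_0]$ lies between $C_k$ and the endpoint of $H_{k_0}$. By Lemma \ref{lem:break} and the independence of the walks, with probability at least $1-Ce^{-ct}$, the maps $h$ and $u$ are not affine on $I$ and $hu^{-1}$ is not affine on $u(I)$. On this event, Lemma \ref{lem:local}(2) gives $\delta_k^t=\delta_k(u^\sharp,h^\sharp)$.

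Let $Y_k^t$ be $\delta_k(u^\sharp,h^\sharp)$ truncated at $\pm8t\,\#K$, and set $Y_k^t=0$ for $k\le t+1$. Then
\begin{equation}\label{step2}
\EE|\delta_k^t-Y_k^t|\le Cte^{-ct}\quad\text{for }k>t+1 .
\end{equation}

\emph{Step 3: we sum the $Y_k^t$.} Let $O_k=(a(h_{T_k})-k,\,a(u_{\check T_k})-k)$ be the pair of overshoots. It is a homogeneous Markov chain on a finite set for the filtration $(\mathcal F_k)$, and $O_0=(0,0)$. By the renewal theorem for the ladder heights, $\PP(O_k=(0,0))$ does not tend to $0$. So $(0,0)$ is recurrent and the chain stays in one irreducible class.

By Lemma \ref{lem:local}(3), $Y_k^t$ is a function of $O_{k_0}$ and of the steps after $T_{k_0}$ and $\check T_{k_0}$, and this function does not depend on $k$. Hence $\EE(Y_k^t\mid\mathcal F_{k_0})=\Phi_t(O_{k_0})$ for some function $\Phi_t$ with $|\Phi_t|\le Ct$. Let $\gamma_t$ be the mean of $\Phi_t$ under the stationary law of the chain.

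The variable $Y_k^t$ is $\mathcal F_{k+R(t+1)}$-measurable. So the variables $Y_k^t-\Phi_t(O_{k_0})$ are martingale differences, bounded by $Ct$, along each residue class of $k$ modulo $(R+1)(t+1)$. By the Poisson equation of the finite irreducible chain, the partial sums of $\Phi_t(O_k)-\gamma_t$ differ by at most $Ct$ from a martingale with increments bounded by $Ct$. Doob's inequality gives, for all $M\ge1$,
\begin{equation}\label{step3}
\EE\max_{M'\le M}\Big|\sum_{k=1}^{M'}Y_k^t-\gamma_tM'\Big|\le Ct^2\sqrt M .
\end{equation}

\emph{Step 4: conclusion.} By Steps 1 and 2, $\EE|Y_k^t-Y_k^{t'}|\le Ct^{-1/13}$ for $t'\ge t$ and $k>t'+1$. Letting $M\to\infty$ in \eqref{step3}, we get $|\gamma_t-\gamma_{t'}|\le Ct^{-1/13}$. So $\gamma_t$ has a limit $\gamma^-$, and $|\gamma_t-\gamma^-|\le Ct^{-1/13}$.

Take $t=\lceil n^{1/20}\rceil$ and $M=\lceil n^{2/3}\rceil$. We have $N\le Rn$, and $\PP(N>M)$ decays faster than any power of $n$. By \eqref{step1}, \eqref{step2} and \eqref{step3}, the expectation in the statement is at most $C(\sqrt n\,t^{-1/13}+t^2n^{1/3})$. This is at most $Cn^{1/2-1/260}$.
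\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cancel}]
Apply \eqref{Lambda} and the second part of Lemma \ref{lem:break} to the three words that appear in $\Gamma$. Together with \eqref{sumdelta}, this gives
\begin{equation}\label{Gamma}
\Big\|\Gamma-2N^--2N^++\sum_{x\in\DD}\delta(u_p,h_q;x)\Big\|_r\le C\log(n+2).
\end{equation}
If $\bar a^\pm=0$, we set $\kappa^\pm=1-\gamma^\pm/2$, with $\gamma^\pm$ given by Proposition \ref{prop:lln}. Otherwise we set $\kappa^\pm=0$. Let $X=\Gamma-2\kappa^-N^--2\kappa^+N^+$. By \eqref{Gamma}, Lemma \ref{lem:moments} and the tail bounds on $N^\pm$,
\begin{equation}\label{crude}
\|X\|_r\le C(pq)^{1/4}n^\varepsilon\quad\text{for all }r\ge1\text{ and }\varepsilon>0 .
\end{equation}

By Lemma \ref{lem:l2} and the Cauchy--Schwarz inequality, the sum of $|\delta|$ over $U$ has bounded expectation. If $\bar a^\pm\ne0$, then $\EE N^\pm\le C$, so by \eqref{Ekt} the same holds for the sum over $\bigcup_kC_k^\pm$. Proposition \ref{prop:lln} handles the remaining points, and we get $\|X\|_1\le Cn^{1/2-1/260}$. Interpolate between this and \eqref{crude}, taken with exponent $2r$ and a small $\varepsilon$. We obtain $\|X\|_r\le Cn^{1/2-\eta}$ for some $\eta>0$, which completes \eqref{cancel}.

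It remains to show that $\kappa^->0$ if $\bar a^-=0$, and likewise for $\kappa^+$. Take $p=q\to\infty$. By Lemma \ref{lem:pivot}(1) and independence, the levels that are pivotal for both walks almost surely have lower density at least $c$.

Let $k\le N^--L$ be such a level. For at least one value of $\xi_k$, the map $h_q$ is not affine on the right half of $c_k$. The same holds for $u_p$. Let $\mathcal C$ be the set of these cells $c_k$ on whose right half neither map is affine. By Lemma \ref{lem:pivot}(2) and (3), $\#\mathcal C\ge cN^--o(\sqrt n)$ in probability.

Suppose that $h_q$ sends a point of $C_{k'}$ to a non-positive integer. Since the walk $a^-$ is recurrent and $K$ contains the integers of $[-R,R]$, the trajectory of this point almost surely visits $K$ at a time at least $q$. For the midpoint of $C_{k'}$, on the event $T_{k'}+t\le q$, this has conditional probability at most $Ct^{-1/13}$ by Lemma \ref{lem:l2}. Every cell of $\mathcal C$ is the closure of some $C_{k'}$ with $k'\le N^-$. With $\mathcal C'$ as in Lemma \ref{lem:short} for $f=h_q$, we therefore have
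\[
\EE\,\#(\mathcal C\setminus\mathcal C')\le C(\sqrt n\,t^{-1/13}+t),
\]
which is $o(\sqrt n)$ for $t=\lceil n^{1/4}\rceil$. At the right end of the line, $\mathcal C'=\mathcal C$ and this estimate is not needed.

Apply Lemma \ref{lem:short} to $h_q$ and to $u_p$, with the same $y$. We get
\[
|h_qu_p^{-1}|\le|h_qy^{-1}|+|u_py^{-1}|\le|h_q|+|u_p|-\#\mathcal C' .
\]
With \eqref{cancel}, this gives $2\kappa^-N^-+2\kappa^+N^+\ge cN^--o(\sqrt n)$ in probability. For each $\varepsilon>0$, the event $\{N^-\ge\sqrt n,\ N^+\le\varepsilon\sqrt n\}$ has probability bounded away from $0$ for large $n$. If $\bar a^+=0$, this follows from Donsker's theorem and the non-degeneracy of the covariance. Otherwise it follows from Donsker's theorem and the tightness of $N^+$. Hence $2\kappa^-+2\varepsilon|\kappa^+|\ge c$ for all $\varepsilon>0$, and $\kappa^->0$.
\end{proof}

\section{Almost additive processes with a growing defect}\label{sec:additive}

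We return to an arbitrary finitely supported admissible $\mu$. Consider real random variables $S_{l,n}=\Psi_{n-l}(s_{l+1},\dots,s_n)$, where the $\Psi_j$ are deterministic and $\Psi_0=0$. Their defect is
\[
\Delta S(l,m,n)=S_{l,n}-S_{l,m}-S_{m,n}.
\]
Processes whose defect is bounded in $\mathrm L^r$ were studied through dyadic decompositions by Mathieu and Sisto \cite{MS} and by P\'eneau \cite{Pe}. We use the decomposition of \cite[Section 3.3]{Pe}, which tolerates any power growth slower than $\sqrt n$.

\begin{Prop}\label{prop:additive}
Assume that for each $r\ge2$ there are $C>0$ and $\eta\in(0,1/2)$ such that $\|\Delta S(l,m,n)\|_r\le C(n-l)^{1/2-\eta}$ for all $l<m<n$. Then there are $\lambda\in\RR$ and $\eta'>0$ such that:
\begin{enumerate}
\item $\EE S_{0,n}=\lambda n+O(n^{1/2-\eta'})$;
\item $\|S_{0,n}-\lambda n\|_r=O(\sqrt n)$ for all $r\ge2$;
\item the covariance matrix of $(S_{0,n},a_n^-,a_n^+)/\sqrt n$ converges.
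\end{enumerate}
\end{Prop}

\begin{proof}
Fix $i\ge0$. Using the binary expansion of $n$, cut $[0,n]$ into dyadic intervals of distinct lengths at least $2^i$ and a last piece of length less than $2^i$. Then halve the dyadic intervals until they have length $2^i$. With $D_{j,k}=\Delta S(k2^j,(k+\frac12)2^j,(k+1)2^j)$, we get
\begin{equation}\label{dyadic}
S_{0,n}=\sum_{0\le k<\lfloor n/2^i\rfloor}S_{k2^i,(k+1)2^i}+\sum_{j>i}\ \sum_{0\le k<\lfloor n/2^j\rfloor}D_{j,k}+\mathcal R_{i,n}.
\end{equation}
The remainder consists of the last piece and of at most $1+\log_2n$ defects. So $\|\mathcal R_{i,n}\|_r\le C_i+Cn^{1/2-\eta}\log(2n)$.

Set $\lambda=\EE S_{0,1}+\sum_{j\ge1}2^{-j}\EE D_{j,0}$. Take expectations in \eqref{dyadic} with $i=0$. The error made by dropping the integer parts is at most
\[
C\sum_{j\ge1}\min(1,n2^{-j})\,2^{j(1/2-\eta)}\le Cn^{1/2-\eta}.
\]
This proves (1).

For fixed $j$, the $D_{j,k}$ are independent and identically distributed. By the Marcinkiewicz--Zygmund inequality, the centred inner sum of index $j$ in \eqref{dyadic} has $\mathrm L^r$ norm at most
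\[
C(n2^{-j})^{1/2}\,2^{j(1/2-\eta)}=C\sqrt n\,2^{-j\eta}.
\]
With $i=0$, this proves (2). For general $i$, it shows that the vector in (3), once centred, is within $C2^{-i\eta}+o(1)$ in $\mathrm L^2$ of a normalized sum of independent and identically distributed vectors. The covariance of that sum converges as $n\to\infty$. Since $i$ is arbitrary, (3) follows.
\end{proof}

\section{On the limit law}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\kappa^\pm$ be given by Theorem \ref{th:cancel}. Set
\[
\Pi^\pm_{l,n}=2\max_{l\le i\le n}a_i^\pm-a_l^\pm-a_n^\pm,\qquad S_{l,n}=|w_{l,n}|-\kappa^-\Pi^-_{l,n}-\kappa^+\Pi^+_{l,n}.
\]
A direct computation gives $\Delta\Pi^\pm=-2N^\pm$. So $-\Delta S$ is the quantity bounded in \eqref{cancel}, and Proposition \ref{prop:additive} applies to $S$. When $\kappa^\pm\ne0$, the walk $a^\pm$ is centred and $\|\Pi^\pm_{0,n}\|_r=O(\sqrt n)$. Hence $\lambda=\ell$ and $\big\||w_n|-\ell n\big\|_r=O(\sqrt n)$ for all $r$. Convergence of the moments will thus follow from convergence in law.

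Fix $\eta\in(0,1/2)$ that works both in \eqref{cancel} for $r=2$ and in Proposition \ref{prop:additive}(1). Let $b=\lfloor n^{1-\eta/2}\rfloor$. The vectors
\[
\big(S_{jb,(j+1)b},\ a^-(w_{jb,(j+1)b}),\ a^+(w_{jb,(j+1)b})\big),\qquad j\ge0,
\]
are independent and identically distributed. Their covariance divided by $b$ converges, and their centred fourth moments are $O(b^2)$. By Donsker's theorem for triangular arrays, their centred partial sums up to $\lfloor nt/b\rfloor$, divided by $\sqrt n$, converge to a Brownian motion $(G_t,B^-_t,B^+_t)$.

We compare the first coordinate with $S_{0,i}-\ell i$. For $i=jb\le n$, the difference is a sum of at most $n/b$ defects and $n/b$ errors in the mean. Its maximum over $j$ has expectation $O(n^{\eta/2}n^{1/2-\eta})=o(\sqrt n)$. For $jb\le i<(j+1)b$ with $i\le n$, Proposition \ref{prop:additive}(2) and the second bound in \eqref{cancel} give, for all $r$ and for $\varepsilon$ small,
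\[
\|S_{0,i}-S_{0,jb}-\ell(i-jb)\|_r\le C\big(\sqrt b+(nb)^{1/4}n^\varepsilon\big)\le Cn^{1/2-\eta/10}.
\]
Taking $r>10/\eta$, we see that the maximum over $i\le n$ is $o(\sqrt n)$ in probability. The centred walks $a^\pm$ satisfy the same bound between consecutive multiples of $b$. Therefore
\[
\frac1{\sqrt n}\big(S_{0,\lfloor nt\rfloor}-\ell nt,\ a^-_{\lfloor nt\rfloor}-\bar a^-nt,\ a^+_{\lfloor nt\rfloor}-\bar a^+nt\big)_{0\le t\le1}
\]
converges in law to $(G,B^-,B^+)$. Finally, $|w_i|=S_{0,i}+\kappa^-\Pi^-_{0,i}+\kappa^+\Pi^+_{0,i}$, and we conclude by the continuous mapping theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
The convergence of moments gives $\mathrm{Var}(|w_n|)/n\to\mathrm{Var}(Z_1)$. It also gives \eqref{mean}, because $\EE\max_{s\le1}B_s^\pm=\sigma^\pm\sqrt{2/\pi}$.

Suppose that one drift vanishes. Since $\kappa^\pm\ge0$, the variable $Z_1$ is the supremum of the centred Gaussian family
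\[
G_1+\kappa^-(2B^-_s-B^-_1)+\kappa^+(2B^+_{s'}-B^+_1),\qquad s,s'\in[0,1].
\]
Let $v$ be the largest variance in this family, and assume that $Z_1$ is Gaussian, possibly constant. Its upper tail dominates that of a centred Gaussian variable of variance $v$, so $\mathrm{Var}(Z_1)\ge v$.

On the other hand, $Z_1$ is $\sqrt v$-Lipschitz along the Cameron--Martin space. Its components $Z^{(k)}$ in the Wiener chaoses therefore satisfy $\sum_{k\ge1}k\|Z^{(k)}\|_2^2\le v$. Since $\mathrm{Var}(Z_1)=\sum_{k\ge1}\|Z^{(k)}\|_2^2$, we get $Z^{(k)}=0$ for $k\ge2$. Then $Z_1(\omega)+Z_1(-\omega)$ is almost surely constant, where $\omega$ is the Brownian path. But this sum equals
\[
2\kappa^-(\max B^--\min B^-)+2\kappa^+(\max B^+-\min B^+),
\]
which is unbounded. So $Z_1$ is neither Gaussian nor constant.

Suppose now that both drifts are non-zero. Then $Z_1=G_1$ is Gaussian. Also $\ell\ge|\bar a^+|>0$, because $|f|\ge|a^+(f)|$. To see that $G_1\ne0$, we may pass to a convolution power and assume that $0<\mu(e)<1$. Then $w_n$ is a product of a binomial number of non-trivial steps. Comparing the binomial laws, the total variation distance between the laws of $w_n$ and $w_{n+\lfloor\sqrt n\rfloor}$ stays bounded away from $1$. If $G_1$ were zero, their lengths would be $\ell n+o(\sqrt n)$ and $\ell n+\ell\sqrt n+o(\sqrt n)$ in probability, a contradiction.
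\end{proof}

The proof does not give the values of $\ell$ and $\kappa^\pm$. It uses the finiteness of the support through the set $K$, and the standard generators through Theorem \ref{th:BB}. We do not know whether a limit of the form \eqref{limit} holds for every finite generating set of $F$.

\end{document}
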